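\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{Propagation of singularities along all abnormal extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the analytic wave-front set of the wave kernel on any complete analytic sub-Riemannian manifold equipped with a generic volume. It consists exactly of the normal extremals, followed at speed $1$, and of all the abnormal extremals, followed at all speeds between $0$ and $1$. The same holds in the Gevrey classes of order $s<2$. Nothing is assumed about the dimension, the rank, the step or the regularity of the singular curves. Some of these singularities are not limits of singularities carried by normal geodesics.
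\end{abstract}

\section{Introduction}
\subsection{Subelliptic waves and abnormal extremals}

On a Riemannian manifold, the wave-front set of the wave kernel is the graph of the geodesic flow \cite{DH72}. On a sub-Riemannian manifold, the wave operator has double characteristics, and the general result is only an inclusion. It is due to Melrose \cite{Mel86}, and it was proved in detail and put in geometric form by Letrouit \cite{Let22}: singularities can travel only along normal geodesics, at speed $1$, or along singular curves, at speed at most $1$.

\smallskip

Colin de Verdi\`ere and Letrouit \cite{CL22} asked whether singular curves really carry singularities, and at which speeds. By separation of variables, they showed that all speeds occur in the flat Martinet and quasi-contact models. We answer the question for an arbitrary distribution, in the analytic and Gevrey categories, when the volume is generic.

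\medskip

Let $M$ be a connected real-analytic manifold of dimension $n$. Let $\D\subset TM$ be a bracket-generating subbundle of rank $m<n$ (hence $m\geq2$), and let $g$ be a metric on $\D$ whose distance $d$ is complete. A \emph{volume} is a smooth positive density $\mu$ on $M$. With $\nabla$ the horizontal gradient, the sub-Laplacian
$$\Delta_\mu=\operatorname{div}_\mu\nabla$$
is essentially self-adjoint in $L^2(\mu)$ \cite{Str86}. The \emph{wave kernel} $K_\mu\in\mathcal D'(\R\times M\times M)$ is the Schwartz kernel of $\sin(t\sqrt{-\Delta_\mu})/\sqrt{-\Delta_\mu}$.

\smallskip

Let $\pi:T^*M\to M$ be the projection. Given a local orthonormal frame $X_1,\dots,X_m$ of $\D$, we set $\sigma_i(\rho)=\langle\rho,X_i\rangle$ for $\rho\in T^*M$, and we write $H_i$ for the Hamiltonian vector field of $\sigma_i$. The principal symbol of $-\Delta_\mu$ is $p=\sum\sigma_i^2$. It vanishes on the annihilator $\D^\perp$. Outside $\D^\perp$, we denote by $\Phi_t$ the Hamiltonian flow of $\sqrt p$. Its orbits project to the normal geodesics, with speed $1$.

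\begin{defi}
An abnormal extremal is an absolutely continuous curve $\lambda$ in $\D^\perp\setminus0$, possibly constant, such that $\dot\lambda=\sum u_iH_i(\lambda)$ almost everywhere for some integrable $u=(u_1,\dots,u_m)$. Its length is $\int|u|\,dt$, and its projection to $M$ is called a singular curve.
\end{defi}

These are the characteristic curves of $\D^\perp$, since the $H_i$ span the symplectic orthogonal of $T\D^\perp$ (see \cite{Mon02}). The two kinds of extremals define two subsets of $T^*\R\times T^*M\times T^*M$:
\begin{align*}
\cN&=\big\{(t,\mp\sqrt{p(\rho)},\Phi_{\pm t}(\rho),\rho):\ t\in\R,\ p(\rho)>0\big\},\\
\cA&=\big\{(t,0,\lambda_1,\lambda_0):\ \text{an abnormal extremal of length $\leq|t|$ joins $\lambda_0$ to $\lambda_1$}\big\}.
\end{align*}
They do not depend on $\mu$. For compact $M$, the theorem of Melrose and Letrouit reads $WF'(K_\mu)\subset\cN\cup\cA$, where the prime means that the sign of the last covector is changed.

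\subsection{Main result}

For $s\geq1$, we denote by $G^s$ the Gevrey class of order $s$ and by $WF_s$ the corresponding wave-front set. Thus $G^1$ is the analytic class and $WF_1$ is the analytic wave-front set. To give a meaning to the word ``generic'', we embed $M$ as a closed analytic submanifold of some $\R^{n'}$ \cite{Gra58}. We let $\cB_s$ be the Banach space of functions $\varphi:\R^{n'}\to\R$ such that
$$\|\varphi\|=\int|\widehat\varphi(\xi)|\,e^{|\xi|^{1/s}}d\xi<\infty .$$
Their restrictions to $M$ are of class $G^s$.

\begin{theo}\label{t:main}
Let $1\leq s<2$, and assume that $\D$ and $g$ are of class $G^s$. Call a volume $\mu$ of class $G^s$ \emph{good} if
\begin{equation}\label{e:main}
WF_s'(K_\mu)=\cN\cup\cA .
\end{equation}
For every volume $\mu$ of class $G^s$, the following holds.
\begin{enumerate}
\item $\cN\subset WF'_s(K_\mu)\subset\cN\cup\cA$.
\item The volume $e^\varphi\mu$ is good for all $\varphi$ in a dense $G_\delta$ subset of $\cB_s$.
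\item If $\mu_1$ is any good volume, then $\mu^{1-a}\mu_1^a$ is good for all $a\in\R$ outside a set of zero logarithmic capacity, and in particular for almost all $a$.
\end{enumerate}
\end{theo}

Point 1 follows from known propagation theorems. The main statement is Point 2. It says that, for a generic volume,
\begin{center}
\textit{every abnormal extremal carries singularities, at every speed between $0$ and $1$.}
\end{center}

\begin{coro}\label{c:supp}
Let $\mu$ be good. Then $K_\mu$ fails to be $G^s$ near $(t,x,y)$ if and only if $x$ and $y$ are joined by a normal geodesic of length $|t|$, or by a singular curve of length at most $|t|$. In particular, $K_\mu$ is $G^s$ outside a closed set of measure zero if and only if the pairs joined by a singular curve form a set of measure zero in $M\times M$.
\end{coro}

The first assertion is the projection of \eqref{e:main}. The second follows because the projection of $\cN$ is a smooth image of the $2n$-dimensional manifold $\R\times\{p=1\}$, and so has measure zero.

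\smallskip

Since wave-front sets are closed, the points of $\cA$ which lie in the closure $\overline{\cN}$ are singular for a classical reason. This reason does not account for Theorem \ref{t:main}.

\begin{prop}\label{p:example}
On $\R^3$, consider the complete analytic structure with orthonormal frame
$$X_1=\partial_x,\qquad X_2=e^{-x\sin y}\,(\partial_y-x^3e^y\partial_z),$$
and the abnormal extremal $\lambda(t)=(0,t,0;\,0,0,1)$. The point $(2\pi,0,\lambda(2\pi),\lambda(0))$ belongs to $\cA$, but not to $\overline{\cN}$.
\end{prop}

\paragraph{Organization of the paper.} Section \ref{s:comments} discusses the scope of the theorem and related work. In Section \ref{s:rays}, we approximate an arbitrary abnormal extremal by a broken normal extremal with a controlled number of corners. In Section \ref{s:waves}, we show that an oscillating perturbation of the volume sends a wave along any such broken extremal. Theorem \ref{t:main} is proved in Section \ref{s:proof}, and Proposition \ref{p:example} in Section \ref{s:example}. The Appendix contains two semiclassical lemmas.

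\section{Comments on the main result}\label{s:comments}
\subsection{Scope of Theorem \ref{t:main}}

\begin{enumerate}
\item The structure $(\D,g)$ is not perturbed. It need not be equiregular, and the symplectic form need not have constant rank on $\D^\perp$. The abnormal extremals may have any corank, may branch, and may have a merely measurable control. One volume works for all of them and for all times.
\item One may keep $\mu$ fixed and add a generic potential instead. The proof for $\Delta_\mu-\varphi$ is the same: the operator $B_\varphi$ of Section \ref{s:waves} becomes multiplication by $-\varphi$, and only the non-zero factors in \eqref{e:wkb} and \eqref{e:transport} change.
\item We do not prove that every volume is good, and the proof does not tell whether a given one, such as Popp's volume, is good. Nor do we claim \eqref{e:main} for the $C^\infty$ wave-front set. In their two models, the singularities found in \cite{CL22} are $C^\infty$ singularities, so that result is not contained in ours.
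\end{enumerate}

\subsection{Geometric comments}

\paragraph{The mechanism.} Consider a wave of frequency $1/h$ located at distance $\delta$ from $\D^\perp$. Its horizontal frequency is only $\delta/h$. It can therefore be deflected in any horizontal direction by a Fourier mode of the volume of frequency $O(\delta/h)$. For a $G^s$ volume, such a mode can have size $\exp(-C(\delta/h)^{1/s})$. We show that about $\delta^{-1/2}$ deflections suffice to follow any abnormal extremal. The resulting amplitude is about
$$\exp\big(-C\delta^{1/s-1/2}h^{-1/s}\big).$$
If $s<2$ and $\delta$ is small, this is too large for $G^s$ regularity. In the proof, $\delta$ is fixed before $h$ tends to $0$. Hence no parametrix is needed at the double characteristics, and this is why no hypothesis on $\D$ appears.

\paragraph{Earlier work.} When $\D^\perp\setminus0$ is symplectic, all abnormal extremals are constant, and propagation was studied through parametrices in \cite{LL82,Mel84}. Savale \cite{Sav19} treated four-dimensional quasi-contact manifolds by means of a normal form. In the analytic and Gevrey categories, upper bounds for general hyperbolic operators are due to Kashiwara and Kawai \cite{KK75}, Sj\"ostrand \cite{Sj82}, Wakabayashi \cite{Wak83}, and Kajitani and Wakabayashi \cite{KW89}. We use them for Point 1. We know of no earlier lower bound which is valid for all distributions and all abnormal extremals.

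\smallskip

Three of our tools have been used elsewhere. Broken bicharacteristics occur in upper bounds for hyperbolic systems \cite{MT86}. Christiansen \cite{Chr05} obtained generic lower bounds on resonances from holomorphic dependence on a potential. Differentiation with respect to several small perturbations, in order to isolate one interaction, is common in inverse problems \cite{KLU18}.

\paragraph{The Sard property.} The last condition in Corollary \ref{c:supp} is the Sard property of sub-Riemannian geometry, for almost every base point. The corollary turns it into a regularity statement for the wave equation. For $C^\infty$ distributions and a fixed base point, the Sard conjecture was recently disproved \cite{LRT26}.

\section{Broken rays close to an abnormal extremal}\label{s:rays}

In this section and the next, $\D$, $g$ and $\mu$ need only be smooth. Covectors are measured with the Riemannian metric induced by $\R^{n'}$. For $\delta>0$, we set $\Sigma_\delta=\{p=\delta^2\}$.

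\begin{defi}
A broken ray of energy $\delta$ consists of times $0=t_0<t_1<\dots<t_{N+1}$ and covectors $\rho_0,\dots,\rho_N\in\Sigma_\delta$ such that, setting
$$q_j=\pi(\rho_j),\qquad \rho_j^-=\Phi_{t_j-t_{j-1}}(\rho_{j-1}),$$
we have $\pi(\rho_j^-)=q_j$ for $1\leq j\leq N$. Its kicks are the covectors $k_j=\rho_j-\rho_j^-\in T^*_{q_j}M$. Its end data are $(t_{N+1},-\delta,\rho_{N+1}^-,\rho_0)$.
\end{defi}

\begin{prop}\label{p:rays}
Let $\alpha_0=(T,0,\lambda_1,\lambda_0)\in\cA$ with $T>0$, and let $1/2<\nu<1$. For all small $\delta$, there is a broken ray of energy $\delta$ with $O(\delta^{-\nu}|\log\delta|)$ kicks, each of size $O(\delta)$, whose end data tend to $\alpha_0$ as $\delta\to0$.
\end{prop}

The following lemma is used to avoid resonant times.

\begin{lemm}\label{l:res}
Let $\Theta$ be a real skew-symmetric $m\times m$ matrix, and let $A(t)=\int_0^te^{t'\Theta}dt'$. For every $L>0$, there is $l\in[L/4,L/2]$ such that $A(l)$ is invertible and $\|A(l)^{-1}A(t)\|\leq6m$ for $0\leq t\leq l$.
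\end{lemm}

\begin{proof}
Diagonalize $\Theta$ in a unitary basis. An eigenvalue $i\omega$ of $\Theta$ gives an eigenvalue of $A(t)$ of modulus $|2\sin(\omega t/2)/\omega|$, or $t$ if $\omega=0$. If $|\omega|L\leq2\pi$, this modulus increases on $[0,L/2]$. Otherwise $\omega l/2$ runs through an interval of length at least $\pi/4$, and the proportion of those $l\in[L/4,L/2]$ for which $|\sin(\omega l/2)|<1/(6m)$ is at most $5/(6m)$. We choose $l$ outside the union of these sets, of which there are at most $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rays}]
Set $r=\delta^\nu$, so that $\delta\leq r$ and $r^2/\delta\to0$.

\smallskip

\textit{Step 1: reduction to a chart.} Parametrize by arc length an abnormal extremal of length at most $T$ from $\lambda_0$ to $\lambda_1$, and extend it by the constant $\lambda_1$ up to time $T$. Cut the result into finitely many pieces, each of which is either constant or of speed $1$, and lies over a chart carrying a frame $X_1,\dots,X_n$ of $TM$ with $X_1,\dots,X_m$ an orthonormal frame of $\D$. By concatenation, it suffices to prove the following for one piece, which we denote by $\lambda:[0,T]\to\D^\perp$.

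\smallskip

\textit{Claim.} Any covector of $\Sigma_\delta$ at distance $O(r)$ from $\lambda(0)$ can be driven to distance $O(r)$ from $\lambda(T)$, in time $T+o(1)$, by the flow $\Phi$ and by $O(r^{-1}|\log r|)$ kicks of size $O(\delta)$. A kick at time $0$ is allowed.

\smallskip

We use the coordinates $(w,\sigma)$ on $T^*M$, where $\sigma=(\sigma_1,\dots,\sigma_m)$, and $w$ consists of the base point and of the $\langle\rho,X_i\rangle$ with $i>m$. The equation $\dot\rho=\sum u_iH_i$ takes the form
\begin{equation}\label{e:system}
\dot w=R(w,\sigma)u,\qquad\dot\sigma=\Omega(w,\sigma)u,
\end{equation}
where $\Omega_{ij}=H_j\sigma_i$ is skew-symmetric. The flow $\Phi$ on $\Sigma_\delta$ corresponds to $u=\sigma/\delta$. The curve $\lambda=(\bar w,0)$ solves \eqref{e:system} with a control $\bar u$ which satisfies
\begin{equation}\label{e:kernel}
\Omega(\lambda(t))\bar u(t)=0\quad\text{for almost every }t .
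\end{equation}
Our kicks will change $\sigma$ within the sphere $|\sigma|=\delta$ and leave $w$ fixed, so they have size $O(\delta)$. We modify $R$ and $\Omega$ outside a neighbourhood of $\lambda([0,T])$ to make them bounded and Lipschitz, with $\Omega$ still skew-symmetric. The curves constructed below stay within $O(r)$ of $\lambda([0,T])$ and are not affected.

\smallskip

\textit{Step 2: a stability estimate.} Consider a broken ray on $[0,t^*]$ with $t^*\leq2T$, and a Lipschitz map $\vartheta:[0,t^*]\to[0,T]$ with $\vartheta(0)=0$ and $0\leq\dot\vartheta\leq2$. Let $U$ and $\bar U$ be the primitives of $u$ and $\bar u$ which vanish at $0$. Then
$$\frac d{dt}(w-\bar w\circ\vartheta)=\big(R(w,\sigma)-R(\lambda\circ\vartheta)\big)u+R(\lambda\circ\vartheta)\frac d{dt}(U-\bar U\circ\vartheta).$$
We integrate the last term by parts and apply Gronwall's lemma. This gives
\begin{equation}\label{e:stab}
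\sup|w-\bar w\circ\vartheta|\leq C\big(|w(0)-\bar w(0)|+\delta+\sup|U-\bar U\circ\vartheta|\big),
\end{equation}
where $C$ depends neither on $\delta$ nor on the number of kicks.

This settles the case where $\lambda$ is constant and $\Omega(\lambda)$ is invertible. No kick is needed there. As long as the orbit stays near $\lambda$, we have $U=\int\Omega^{-1}\dot\sigma\,dt=O(\delta)$, by integration by parts. By \eqref{e:stab} with $\vartheta(t)=t$, the orbit stays within $O(r)$ of $\lambda$ up to time $T$.

\smallskip

\textit{Step 3: a polygon.} In the remaining cases, there is a polygonal path $P:[0,T]\to\R^m$ of speed $1$, starting at $0$, with $O(1/r)$ edges of length at most $r$, such that
\begin{equation}\label{e:polygon}
|P(t)-\bar U(t)|\leq2r,\qquad|\Omega(\lambda(t))\dot P(t)|\leq Cr .
\end{equation}
If $\lambda$ is constant, $P$ goes back and forth along a unit vector of $\ker\Omega(\lambda)$. If $\lambda$ has speed $1$, cut $[0,T]$ into $O(1/r)$ intervals of length at most $r$. By Carath\'eodory's theorem, the mean of $\bar u$ on such an interval is a convex combination of $m+1$ unit vectors $\bar u(t')$, with $t'$ in the interval and satisfying \eqref{e:kernel}. We let $\dot P$ take these values during the corresponding fractions of the interval. Then $P=\bar U$ at the ends of the intervals. The second bound in \eqref{e:polygon} holds because $\Omega\circ\lambda$ is Lipschitz.

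\smallskip

\textit{Step 4: one arc.} Let $e$ be a unit vector and let $\Omega_0$ be a skew-symmetric matrix. Suppose that the current point $(w,\sigma)$ satisfies
\begin{equation}\label{e:hyp}
|\Omega_0e|\leq C_1r,\qquad\|\Omega(w,\sigma)-\Omega_0\|\leq C_1r .
\end{equation}
Let $0<L\leq r$. We show that one kick, followed by the flow during a time $l\in[L/4,L/2]$, produces an arc such that
\begin{equation}\label{e:arc}
\int_0^lu\,dt=\beta le,\qquad\text{with }\beta=1+O(r^2/\delta).
\end{equation}
Take $l$ and $A$ from Lemma \ref{l:res}, with $\Theta=\Omega_0/\delta$. For $b\in\R^m$ with $|b|\leq1/2$, let $\beta=\beta(b)$ be the positive number such that $|\beta e+b|=1$. It is continuous in $b$, and $|\beta-1|\leq|b|$. We kick so that $u(0)=\beta e+b$. Along the flow,
$$\delta\frac d{dt}(u-\beta e)=\Omega_0(u-\beta e)+f_b,\qquad f_b=(\Omega(w,\sigma)-\Omega_0)u+\beta\Omega_0e .$$
The point $(w,\sigma)$ moves at bounded speed and $l\leq r$, so $|f_b|\leq Cr$ on $[0,l]$. Duhamel's formula gives
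$$\int_0^l(u-\beta e)\,dt=A(l)\big(b-\Psi(b)\big),\qquad\Psi(b)=-\frac1\delta\int_0^lA(l)^{-1}A(l-t)f_b(t)\,dt .$$
The map $\Psi$ is continuous and $|\Psi|\leq Cr^2/\delta$, which is less than $1/2$ for small $\delta$. Brouwer's theorem gives a fixed point of $\Psi$, and \eqref{e:arc} follows.

\smallskip

\textit{Step 5: following the polygon.} We keep track of a parameter $\vartheta^*$ on $P$, starting from $0$. Let $e$ be the direction of the current edge, and let $L$ be the length which remains on it. If $L\leq r^2$, we move $\vartheta^*$ to the end of the edge and do nothing else. If $L>r^2$, we apply Step 4 with $\Omega_0=\Omega(\lambda(\vartheta^*))$, and we increase $\vartheta^*$ by $\beta l\in[L/8,L]$.

We must check that \eqref{e:hyp} holds at each stage with the same constant $C_1$. On the ray built so far, define $\vartheta$ by $\vartheta(0)=0$ and $\dot\vartheta=\beta$. The skipped parts of $P$ have total length $O(r)$, so $\vartheta^*-\vartheta=O(r)$. By \eqref{e:arc}, $U-P\circ\vartheta=O(r)$ at the ends of the arcs. The same holds inside the arcs, which last at most $r$. Hence \eqref{e:polygon} and \eqref{e:stab} give $w-\bar w\circ\vartheta=O(r)$, with a constant independent of the stage. Together with \eqref{e:polygon}, this implies \eqref{e:hyp}.

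Each edge requires $O(|\log r|)$ arcs. At the end, $\vartheta=T+O(r)$, and the elapsed time is $T+O(r+r^2/\delta)$. This proves the Claim.
\end{proof}

\section{Waves scattered along a broken ray}\label{s:waves}

\subsection{Dependence on the volume}

Fix $\mu$, and write $\Delta=\Delta_\mu$, $\Box=\partial_t^2-\Delta$ and $S(t)=\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$. We have
$$\Delta_{e^\varphi\mu}=\Delta+B_\varphi,\qquad B_\varphi f=g(\nabla\varphi,\nabla f).$$
We extend $g$ as a complex bilinear form, so that $B_\varphi$ is defined for complex $\varphi$. For $t>0$, the solution of $(\Box-B_\varphi)u=0$ with Cauchy data $(0,f)$ is $S^\varphi(t)f$, where
\begin{equation}\label{e:dyson}
S^\varphi(t)=S(t)+\sum_{k\geq1}\int_{0<t_1<\dots<t_k<t}S(t-t_k)B_\varphi S(t_k-t_{k-1})\cdots B_\varphi S(t_1)\,dt_1\cdots dt_k .
\end{equation}
Indeed, $\|S(t)\|\leq t$ and $\|\nabla S(t)\|\leq1$ in $L^2$, and supports propagate at speed at most $1$ \cite{Mel86}. Thus, if $f$ has compact support and $Q$ is a compact set containing the $t$-neighbourhood of this support, the series converges and
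\begin{equation}\label{e:bound}
\|S^\varphi(t)f\|_{L^2}\leq t\exp\big(t\|\nabla\varphi\|_{L^\infty(Q)}\big)\|f\|_{L^2}.
\end{equation}
For functions $W_1,\dots,W_N$, we consider the multilinear term
$$S[W_1,\dots,W_N]=\partial_{a_1}\cdots\partial_{a_N}S^{a_1W_1+\dots+a_NW_N}\big|_{a=0}.$$
It is the $N$-th term of \eqref{e:dyson}, with the $B_{W_j}$ inserted in all $N!$ possible orders. We shall choose $W_j$ so that it produces the $j$-th kick of a broken ray. To rule out cancellations, we first arrange that only one order contributes.

\subsection{Rays in general position}

Consider a broken ray of energy $\delta$ and duration $T=t_{N+1}$. For $\rho\in\Sigma_\delta$, let $V(\rho)=\delta^{-1}\sum\sigma_i(\rho)X_i$ be the velocity of the corresponding geodesic. We define sets $Z_j\subset[0,T+3]\times T^*M$, which record where a wave can be after it has received the kicks $k_1,\dots,k_j$.
\begin{itemize}
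\item $Z_0$ is the orbit $\{(t,\Phi_t(\rho_0))\}$.
\item $Z_j$ consists of the points $(t,\rho+k_j)$ with $(t,\rho)\in Z_{j-1}$ and $\pi(\rho)=q_j$, together with the forward $\Phi$-orbits of those for which $\rho+k_j\in\Sigma_\delta$.
\end{itemize}
A compact immersed arc passes finitely many times through a given point. Hence each $Z_j$ is a finite union of points and compact smooth arcs. We write $\pi(Z_j)$ for its projection to $M$.

\begin{defi}
The ray is in general position if $N\geq1$ and, for some $\ell\in(0,1]$ larger than all the $t_{j+1}-t_j$, the following holds.
\begin{enumerate}
\item[(a)] For $0\leq j\leq N$, there is a smooth real function $\psi_j$ on a neighbourhood of the closed $d$-ball $\overline B(q_j,2\ell)$, with $|\nabla\psi_j|=\delta$ and $d\psi_j(q_j)=\rho_j$.
\item[(b)] $V(\rho_j)\neq V(\rho_j^-)$ for $1\leq j\leq N$.
\item[(c)] $q_i\notin\pi(Z_j)$ for $j+2\leq i\leq N$.
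\end{enumerate}
\end{defi}

\begin{lemm}\label{l:general}
Any broken ray can be put in general position by inserting finitely many zero kicks, and then making an arbitrarily small perturbation.
\end{lemm}

\begin{proof}
Take a compact neighbourhood of the ray in $\Sigma_\delta$. If $\ell$ is small, every $\rho$ in this neighbourhood has the two following properties, where $q=\pi(\rho)$.

First, there is a function as in (a) with differential $\rho$ at $q$. This is the local solvability of the eikonal equation, with parameters, and it holds because $V(\rho)\neq0$.

Second, for $0<t\leq\ell$, the map
$$\R\times(\Sigma_\delta\cap T_q^*M)\ni(t',\rho')\longmapsto\pi\Phi_{t'}(\rho')=q+t'V(\rho')+O(t'^2)$$
has rank at least $2$ at $(t,\rho)$. Indeed, $V$ is a submersion onto the unit sphere of $\D_q$, and $m\geq2$.

Insert zero kicks so that all arcs last less than $\ell$. Keep $\rho_0$, $t_1$ and $t_{N+1}$, and choose new values of $(\rho_j,t_{j+1})$ for $j=1,\dots,N-1$ in turn. At stage $j$, the covector $\rho_j^-$ and the sets $Z_0,\dots,Z_{j-1}$ are already fixed. We need $\rho_j\in\Sigma_\delta\cap T^*_{q_j}M$ and $t_{j+1}$ such that
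$$V(\rho_j)\neq V(\rho_j^-),\qquad\pi\Phi_{t_{j+1}-t_j}(\rho_j)\notin\pi(Z_0)\cup\dots\cup\pi(Z_{j-1}).$$
Both conditions are open and dense; for the second one, this is because finitely many smooth arcs cannot contain a surface. Finally, choose $\rho_N$ satisfying (b). Since $\pi:\Sigma_\delta\to M$ is a submersion, all new values can be taken as close as we like to the old ones.
\end{proof}

\begin{lemm}\label{l:first}
Let the ray be in general position, and let $1\leq j\leq N$. If $(t,\rho)\in Z_{j-1}$ satisfies $\pi(\rho)=q_j$ and $t\leq t_j+\ell$, then $(t,\rho)=(t_j,\rho_j^-)$.
\end{lemm}

\begin{proof}
The geodesic issued from $\rho_i$ is an integral curve of $\nabla\psi_i/\delta$. By (a), it is therefore minimizing during the time $2\ell$. In particular $d(q_{j-1},q_j)=t_j-t_{j-1}>0$.

We argue by induction on $j$. The point $(t,\rho)$ lies on an orbit of $Z_{j-1}$ which starts over $q_{j-1}$, at a time
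$$t'\leq t-d(q_{j-1},q_j)\leq t_{j-1}+\ell .$$
By the induction hypothesis, or by the definition of $Z_0$ if $j=1$, this orbit starts at $(t_{j-1},\rho_{j-1})$. Since $t-t_{j-1}<2\ell$, we get $t-t_{j-1}=d(q_{j-1},q_j)$, that is, $t=t_j$.
\end{proof}

\subsection{The scattered wave}

The semiclassical terminology used here is recalled in the Appendix.

\begin{prop}\label{p:waves}
Consider a broken ray in general position, and a neighbourhood $\mathcal U$ of its end data. For $1\leq j\leq N$, set
\begin{equation}\label{e:W}
W_j=\chi_je^{i(\psi_j-\psi_{j-1})/h},
\end{equation}
where $\chi_j\in C_0^\infty(B(q_j,\eps))$ is non-negative and $\chi_j(q_j)=1$. Let $\mathcal K_h$ be the kernel of $S[W_1,\dots,W_N]$. If $\eps$ is small enough, then $WF'_h(\mathcal K_h)$ meets $\mathcal U$.
\end{prop}

\begin{proof}
Choose $\chi_0$ near $q_0$ in the same way. Write $B_j=B_{W_j}$ and $\gamma_j(t)=\pi\Phi_{t-t_j}(\rho_j)$. We work for $0\leq t\leq T+2$.

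\smallskip

\textit{Step 1: WKB solutions.} We construct, for $t\leq t_j+2\ell$, functions
\begin{equation}\label{e:wkb}
\tilde v_j=(i/h)^ja_je^{i(\psi_j-\delta t)/h},\qquad a_j\sim\sum_{k\geq0}h^ka_{j,k}.
\end{equation}
By the eikonal equation,
$$\Box\big(ae^{i(\psi_j-\delta t)/h}\big)=\Big(-\frac{2i\delta}hL_ja+\Box a\Big)e^{i(\psi_j-\delta t)/h},\qquad L_j=\partial_t+\frac{\nabla\psi_j}\delta+\frac{\Delta\psi_j}{2\delta}.$$
For $j=0$, we solve the transport equations with $a_0|_{t=0}=\chi_0$, so that $\Box\tilde v_0$ is negligible.

Suppose that $a_{j-1}$ has been constructed, and that its support shrinks, as $\eps\to0$, to the graph of $\gamma_{j-1}$ over $[t_{j-1},t_{j-1}+2\ell]$. Then $B_j\tilde v_{j-1}$ is supported close to $(t_j,q_j)$, and we extend it by zero to later times. By \eqref{e:W}, its phase is exactly $\psi_j-\delta t$. We can thus make $\Box\tilde v_j-B_j\tilde v_{j-1}$ negligible, by solving transport equations with zero data in the past. The support of $a_j$ then has the required property. Since
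$$g(\nabla\psi_j-\nabla\psi_{j-1},\nabla\psi_{j-1})=-\tfrac12|\nabla\psi_j-\nabla\psi_{j-1}|^2,$$
the leading transport equation is
\begin{equation}\label{e:transport}
4\delta L_ja_{j,0}=|\nabla\psi_j-\nabla\psi_{j-1}|^2\chi_ja_{j-1,0}.
\end{equation}
The operator $L_j$ is real, and $\nabla\psi_j\neq\nabla\psi_{j-1}$ at $q_j$ by (b). By induction, $a_{j,0}\geq0$ everywhere and $a_{j,0}(t,\gamma_j(t))>0$ for $t_j\leq t\leq t_j+2\ell$. Consequently
\begin{equation}\label{e:nonzero}
(T,-\delta,\rho_{N+1}^-)\in WF_h(\tilde v_N).
\end{equation}

\textit{Step 2: exact solutions.} Let $v_0$ solve $\Box v_0=0$ with the Cauchy data of $\tilde v_0$. For $j\geq1$, let $v_j$ solve $\Box v_j=B_jv_{j-1}$ with zero Cauchy data. By finite speed of propagation, these sources vanish near $t=0$.

We regard $Z_j$ as a subset of $\{\tau=-\delta\}$, where $\tau$ is dual to $t$. We claim that
\begin{equation}\label{e:near}
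\text{any neighbourhood of $Z_j$ contains $WF_h(v_j)$, if $\eps$ is small enough.}
\end{equation}
By Lemma \ref{l:propag}, $v_0-\tilde v_0$ is negligible for $t\leq2\ell$. The same lemma, applied to the product of $v_0$ by a cut-off in time, gives \eqref{e:near} for $j=0$. Next, $B_j$ restricts the wave-front set to the points over $\operatorname{supp}\chi_j$, and translates it by $d\psi_j-d\psi_{j-1}$, which equals $k_j$ at $q_j$. So \eqref{e:near} follows by induction from Lemma \ref{l:propag}, since $Z_{j-1}$ is compact and $\Sigma_\delta$ is closed.

We now show by induction that $v_j-\tilde v_j$ is negligible for $t\leq t_j+\ell$. It suffices to compare the sources. For $t\leq t_{j-1}+\ell$, the function $B_j(v_{j-1}-\tilde v_{j-1})$ is negligible by the induction hypothesis. The interval $[t_{j-1}+\ell,t_j+\ell]$ does not contain $t_j$. On this interval $B_j\tilde v_{j-1}$ vanishes, and $B_jv_{j-1}$ is negligible by \eqref{e:near} and Lemma \ref{l:first}. This completes the induction. As $T<t_N+\ell$, \eqref{e:nonzero} also holds for $v_N$.

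\smallskip

\textit{Step 3: the other orders.} For $J\subset\{1,\dots,N\}$, let $S_J=S[(W_j)_{j\in J}]$, with $S_\emptyset=S$, and set
$$u_J=\partial_tS_J\big(v_0|_{t=0}\big)+S_J\big(\partial_tv_0|_{t=0}\big).$$
Then $u_\emptyset=v_0$. For $J\neq\emptyset$, the function $u_J$ has zero Cauchy data and
$$\Box u_J=\sum_{i\in J}B_iu_{J\setminus\{i\}}.$$
By (c) and \eqref{e:near}, $B_iv_j$ is negligible when $i\geq j+2$. It follows by induction on $j=|J|$ that $u_J-v_j$ is negligible if $J=\{1,\dots,j\}$, and that $u_J$ is negligible otherwise.

Hence \eqref{e:nonzero} holds for $u_{\{1,\dots,N\}}$. The wave-front set of the Cauchy data of $v_0$ is contained in $d\psi_0(\operatorname{supp}\chi_0)$. By \eqref{e:compose}, $WF_h'(\mathcal K_h)$ contains a point $(T,-\delta,\rho^-_{N+1},\rho)$ with $\rho$ in this set. For small $\eps$, this point lies in $\mathcal U$.
\end{proof}

\section{Wave-front set of the kernel}\label{s:proof}

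We now prove Theorem \ref{t:main}. Point 1 is proved in Section \ref{s:upper}, and Points 2 and 3 in Section \ref{s:lower}.

\subsection{The inclusions $\cN\subset WF_s'(K_\mu)\subset\cN\cup\cA$}\label{s:upper}

We use two known results. The first is the propagation theorem for microhyperbolic operators. It is proved in \cite{KK75} for $s=1$ (see also \cite{Sj82,Wak83}), and in \cite{KW89} for $1<s<2$.

\begin{theo}\label{t:micro}
Let $1\leq s<2$. Let $\mathcal P$ be a second-order differential operator with $G^s$ coefficients, whose principal symbol is hyperbolic with respect to $dt$. Let $z$ be a characteristic covector. Consider the first non-zero homogeneous term in the Taylor expansion of the principal symbol at $z$, and let $\Gamma_z$ be the component of $\partial_\tau$ in the set where this term does not vanish. Let $f$ be a real analytic function near $z$, with $f(z)=0$ and $H_f(z)\in\Gamma_z\cup-\Gamma_z$. If $z\notin WF_s(\mathcal Pu)$, and if $WF_s(u)\subset\{f\geq0\}$ near $z$, then $z\notin WF_s(u)$.
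\end{theo}

The second is the viability theorem \cite[Chapter 4, Section 2]{CLSW98}. Let $F$ be a locally closed subset of a Euclidean space, and let $\mathcal V(z)$ be a non-empty compact convex set of vectors, depending continuously on $z$. Suppose that, whenever an open ball disjoint from $F$ has a point $z\in F$ on its boundary, some vector of $\mathcal V(z)$ is tangent to the ball at $z$. Then every point of $F$ is the origin of a Lipschitz curve in $F$ with $\dot z\in\mathcal V(z)$ almost everywhere.

\smallskip

Let $K_+=\mathbf 1_{t>0}K_\mu$, and let $\Box$ act in the variables $(t,x)$. Then $\Box K_+$ is a delta distribution on $\{t=0,\ x=y\}$, with a $G^s$ density. So $WF_s'(\Box K_+)$ is contained in $\Lambda=\{t=0,\ \lambda_1=\lambda_0\}$. Set $F=WF'_s(K_+)\setminus\Lambda$. By elliptic regularity, $F\subset\{t\geq0,\ \tau^2=p(\lambda_1)\}$.

In local coordinates, let $\{f<0\}$ be a ball disjoint from $F$, with $z\in F$ on its boundary. By Theorem \ref{t:micro}, $H_f(z)\notin\pm\Gamma_z$. We deduce that
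\begin{equation}\label{e:tangent}
\Big(-\partial_t+\sum u_iH_i\Big)f(z)=0\quad\text{for some $u$ with }|u|\leq1,
\end{equation}
where the $H_i$ act on $\lambda_1$. Indeed, if $\tau\neq0$, then $\Gamma_z$ is a half-space bounded by the kernel of $d(p-\tau^2)$, and \eqref{e:tangent} holds with $u=\sigma/\tau$. If $\tau=0$, then $\Gamma_z=\{d\tau>|d\sigma|\}$, so $|\partial_tf|^2\leq\sum|H_if|^2$ at $z$, which is \eqref{e:tangent}.

Near a point where $\tau\neq0$, we apply the viability theorem to the single vector field given by $u=\sigma/\tau$. Near a point where $\tau=0$, we apply it to the set of all vectors $-\partial_t+\sum u_iH_i$ with $|u|\leq1$. Thus each point of $F$ is the origin of a curve in $F$ along which $t$ decreases at rate $1$, while $\tau$ and $\lambda_0$ are constant. If $\tau\neq0$, this curve is a bicharacteristic. If $\tau=0$, then $\lambda_1$ stays in $\D^\perp$ and satisfies $\dot\lambda_1=\sum u_iH_i$ with $|u|\leq1$.

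The distance $d$ is complete and these equations are linear in the fibres. So, in finite time, the curve can neither go to infinity nor reach the zero section. Since $t\geq0$ on $F$, a maximal curve must end on $\Lambda$. This proves that $WF_s'(K_\mu)\subset\cN\cup\cA$ over $t>0$, and that $F$ has no point over $t=0$. The inclusion for $t\leq0$ follows from $K_\mu(t)=K_+(t)-K_+(-t)$ and $\Box K_\mu=0$.

\smallskip

Finally, let $p(\rho)>0$. The restriction of $\partial_tK_\mu$ to $t=0$ is the kernel of the identity. Hence the $C^\infty$ wave-front set $WF'(K_\mu)$ contains $(0,\tau,\rho,\rho)$ for some $\tau$, and necessarily $\tau^2=p(\rho)$. Both signs of $\tau$ occur, because $K_\mu$ is odd in $t$. By propagation along bicharacteristics \cite{DH72}, $\cN\subset WF'(K_\mu)\subset WF'_s(K_\mu)$.

\subsection{The inclusion $\cA\subset WF_s'(K_\mu)$ for generic $\mu$}\label{s:lower}

Fix a countable dense subset $\cA_0$ of $\cA\cap\{t>0\}$. The wave-front set of a wave kernel is closed and invariant under $(t,\tau)\mapsto(-t,-\tau)$. By Point 1, a volume is therefore good as soon as this wave-front set contains $\cA_0$.

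Let $\alpha_0=(T,0,\lambda_1,\lambda_0)\in\cA_0$. Take analytic charts near $\pi(\lambda_1)$ and $\pi(\lambda_0)$, and let $K^\varphi(t,x,y)$ be the kernel of $S^\varphi$ with respect to $dy$. For real $\varphi$ of class $G^s$, it differs from $K_{e^\varphi\mu}$ by a positive $G^s$ factor. Let $\chi$ be a product of cut-offs in $t$, $x$ and $y$, supported in $\{t>0\}$ and equal to $1$ near the base point of $\alpha_0$. For $\alpha=(t',\tau,x',\xi,y',\eta)$, consider the FBI transform
$$\mathcal T_{\alpha,h}(\varphi)=\int e^{-i(t\tau+x\cdot\xi-y\cdot\eta)/h}\,e^{-|(t,x,y)-(t',x',y')|^2/2h}\,(\chi K^\varphi)(t,x,y)\,dt\,dx\,dy .$$
By \eqref{e:dyson} and \eqref{e:bound}, it is an entire function of $\varphi$, and
\begin{equation}\label{e:Tbound}
|\mathcal T_{\alpha,h}(\varphi)|\leq C\exp\big(C\|\nabla\varphi\|_{L^\infty(Q)}\big),
\end{equation}
where the compact set $Q$ and the constant $C$ do not depend on $\alpha$ or $h$. For an integer $k\geq1$, let $\cE_k(\alpha_0)$ be the set of real $G^s$ functions $\varphi$ such that
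$$|\mathcal T_{\alpha,h}(\varphi)|\leq k\exp(-h^{-1/s}/k)\qquad\text{for }|\alpha-\alpha_0|<1/k\text{ and }0<h\leq1 .$$
By the FBI characterization of $WF_s$ \cite{Sj82,GJ20}, we have $\alpha_0\notin WF_s'(K_{e^\varphi\mu})$ if and only if $\varphi\in\cE_k(\alpha_0)$ for some $k$.

We also use the two-constants theorem \cite{Ran95}. Let $Y$ be a compact set of positive capacity in an open disc, and let $a_0$ be a point of the disc. There is $\theta\in(0,1]$ such that $|f(a_0)|\leq(\sup_Y|f|)^\theta(\sup|f|)^{1-\theta}$ for every bounded holomorphic function $f$ on the disc.

\begin{proof}[Proof of Point 2]
The elements of $\cB_s$ whose restriction to $M$ lies in $\cE_k(\alpha_0)$ form a closed set. By Baire's theorem, it suffices to show that this set has empty interior. Suppose that it contains a closed ball of radius $2r_0$ and centre $\varphi_0$. For real $\varphi$, the number $\mathcal T_{\alpha,h}(\varphi)$ depends only on the volume $e^\varphi\mu$. So we may replace $\mu$ by $e^{\varphi_0}\mu$ and assume that $\varphi_0=0$. Let $\mathcal U\subset\{|\alpha-\alpha_0|<1/k\}$ be an open neighbourhood of $\alpha_0$ over which $\chi=1$. All estimates below are uniform for $\alpha\in\mathcal U$.

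Let $\varphi$ belong to the complexification of $\cB_s$, with $\|\varphi\|\leq r_0$. The function
$$a\longmapsto\mathcal T_{\alpha,h}(\operatorname{Re}\varphi+a\operatorname{Im}\varphi)$$
is uniformly bounded for $|a|<2$, and is at most $k\exp(-h^{-1/s}/k)$ in modulus on $[-1,1]$. The two-constants theorem at $a_0=i$ gives $|\mathcal T_{\alpha,h}(\varphi)|\leq C\exp(-ch^{-1/s})$, with $c>0$ independent of $\varphi$. Let $\mathcal T_{\alpha,h}[f_1,\dots,f_N]$ denote the $N$-th differential of $\mathcal T_{\alpha,h}$ at $0$. Cauchy's inequalities give
\begin{equation}\label{e:cauchy}
\big|\mathcal T_{\alpha,h}[f_1,\dots,f_N]\big|\leq C(N/r_0)^N\exp(-ch^{-1/s})\prod_{j=1}^N\|f_j\| .
\end{equation}
The essential point is that $c$ does not depend on $N$.

Since $s<2$, we can choose $\nu$ with $1/2<\nu<1/s$. The rays of Proposition \ref{p:rays} then satisfy
$$\sum_j|k_j|^{1/s}=O\big(\delta^{1/s-\nu}|\log\delta|\big)\longrightarrow0\qquad\text{as }\delta\to0 .$$
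We fix one of them whose end data lie in $\mathcal U$ and for which this sum is less than $c$. By Lemma \ref{l:general}, we may assume that it is in general position. Choose $\kappa_j>|k_j|$ such that $\sum\kappa_j^{1/s}<c$, and define $W_j$ by \eqref{e:W}, with $\eps$ small.

The phase of $W_j$ has differential $k_j$ at $q_j$. Lemma \ref{l:approx} therefore gives functions $f_j$, depending on $h$, such that
$$\|f_j\|\leq Ch^{-n'}\exp\big(\kappa_j^{1/s}h^{-1/s}\big),\qquad\|\nabla(f_j-W_j)\|_{L^\infty(Q)}=O(h^\infty).$$
By \eqref{e:cauchy}, $\mathcal T_{\alpha,h}[f_1,\dots,f_N]=O(h^\infty)$. By \eqref{e:Tbound}, this multilinear form is also bounded by $C_N\prod\|\nabla f_j\|_{L^\infty(Q)}$, for arbitrary smooth arguments. As $\nabla W_j=O(1/h)$, we obtain
$$\mathcal T_{\alpha,h}[W_1,\dots,W_N]=O(h^\infty).$$
The left-hand side is the FBI transform of $\chi\mathcal K_h$. So $WF_h'(\mathcal K_h)$ does not meet $\mathcal U$, which contradicts Proposition \ref{p:waves}.
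\end{proof}

\begin{proof}[Proof of Point 3]
Write $\mu_1=e^\varphi\mu$, so that $\mu^{1-a}\mu_1^a=e^{a\varphi}\mu$. The values of $a$ for which this volume is not good are covered by the countably many compact sets
$$\{a\in[-k,k]:\ a\varphi\in\cE_k(\alpha_0)\},\qquad\alpha_0\in\cA_0,\quad k\geq1 .$$
Suppose that one of them has positive capacity. Apply the two-constants theorem to $a\mapsto\mathcal T_{\alpha,h}(a\varphi)$ on the disc $|a|<2k$, at $a_0=1$. With \eqref{e:Tbound}, this gives $\varphi\in\cE_{k'}(\alpha_0)$ for some $k'$, which is impossible because $\mu_1$ is good. So all these sets have zero capacity, and so does their union.
\end{proof}

\section{A singular curve which normal geodesics cannot follow}\label{s:example}

In this section we prove Proposition \ref{p:example}. Set $G=e^{x\sin y}$. The structure has step $4$ on $\{x=0\}$ and step $2$ elsewhere. It is complete, because on a horizontal curve of bounded length one bounds successively $x$, $y$ and $z$. In the dual coordinates $(\xi,\eta,\zeta)$, we have $\sigma_1=\xi$ and $\sigma_2=G^{-1}(\eta-\zeta x^3e^y)$. The curve $\lambda$ is an integral curve of $H_2$ contained in $\D^\perp$, so the given point belongs to $\cA$.

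On $\{p=1\}$, write $\sigma=(\sin\theta,\cos\theta)$. Along the flow, $\zeta$ is constant and
\begin{gather}
\dot x=\sin\theta,\qquad\dot y=G^{-1}\cos\theta,\qquad\dot\theta=\sin y\cos\theta+3G^{-1}\zeta x^2e^y,\label{e:ode}\\
\eta=G\cos\theta+\zeta x^3e^y,\qquad\dot\eta=G^{-1}\zeta x^3e^y\cos\theta+x\cos y\cos^2\theta .\label{e:eta}
\end{gather}

Suppose that the point belongs to $\overline\cN$. By homogeneity, and since $\Phi_{-t}(\rho)=-\Phi_t(-\rho)$, there is a sequence of solutions with the following properties: their durations tend to $2\pi$, their endpoints tend to $(0,0,0)$ and $(0,2\pi,0)$, $|\zeta|\to\infty$, and $\eta(0)=o(|\zeta|)$. They project into a fixed compact set, so $|\dot\eta|\leq C(1+|\eta|)$. Hence $\eta=o(|\zeta|)$ uniformly, and $x\to0$ uniformly by \eqref{e:eta}. The equation for $y$ then gives
$$\int(1-\cos\theta)\,dt\to0,\qquad y(t)-t\to0\quad\text{uniformly}.$$
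The equations are invariant under $(x,y,\theta,\zeta)\mapsto(-x,y-\pi,-\theta,-e^\pi\zeta)$. After extracting a subsequence, we may thus assume that $\zeta\to+\infty$, and restrict to a time interval $I$ of length $\pi/2$ on which $\sin y\geq1/2$. We set
$$\eps=\zeta^{-1/3},\qquad b=e^{y/3}x/\eps,\qquad E=\eta-1 .$$

\textit{Step 1: $E$ tends to $0$.} Multiply the equation for $\theta$ by $\eps\cos\theta$ and integrate. This gives $\int_IG^{-1}e^{y/3}b^2\cos\theta\,dt=O(\eps)$, and therefore
$$\int_Ib^2\,dt=o(1)\,\big(1+\sup_Ib^2\big).$$
On the other hand, $\eta=G\cos\theta+b^3$, and Gronwall's lemma for $\eta$ gives $1+\sup_Ib^2\leq C(1+\inf_Ib^2)$. Hence $b$ is bounded, $x=O(\eps)$, and $\int_Ib^2\to0$. By \eqref{e:eta}, both $E$ and $\dot E$ tend to $0$ in $L^1(I)$. So $E\to0$ uniformly on $I$, and
\begin{equation}\label{e:b}
b^3=E+1-\cos\theta+O(\eps).
\end{equation}

\textit{Step 2: $E$ is almost decreasing.} By \eqref{e:ode} and \eqref{e:eta},
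$$\frac d{dt}(3E-x\sin\theta)=-\sin^2\theta+x\cos^2\theta\,(3\cos y-\sin y).$$
Hence, for $t<t'$ in $I$,
\begin{equation}\label{e:mono}
E(t')-E(t)=-\frac13\int_t^{t'}\sin^2\theta+O(\eps).
\end{equation}

\textit{Step 3: duration of a turn.} While $\cos\theta\leq1/2$, \eqref{e:b} gives $b^3\geq1/4$, so $c/\eps\leq\dot\theta\leq C/\eps$. Such a phase lasts $O(\eps)$, and a complete one contributes at least $c\eps$ to $\int\sin^2\theta$. While $\cos\theta\geq1/2$, we have $\dot\theta\geq1/4$ and $\ddot x\geq1/8$. As $x=O(\eps)$, such a phase lasts $O(\sqrt\eps)$. So $\theta$ increases, and each turn takes a time $O(\sqrt\eps)$.

Suppose now that $|E|\geq\kappa$ during a turn, where $\kappa/\eps$ is large and $\kappa\leq1$. Where $|\theta|\leq\sqrt\kappa$ modulo $2\pi$, \eqref{e:b} gives $|b|^3\geq\kappa/4$, and hence $\dot\theta\geq c\kappa^{2/3}/\eps$. On the two intervals where $\sqrt\kappa\leq|\theta|\leq\pi/3$, we have $|\dot x|\geq\sqrt\kappa/2$. Such a turn therefore takes a time $O(\eps/\sqrt\kappa)$.

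\smallskip

\textit{Step 4: conclusion.} The middle third of $I$ contains at least $c/\sqrt\eps$ turns. By \eqref{e:mono}, it contains a time $t_0$ with $|E(t_0)|\geq c'\sqrt\eps$. Assume that $E(t_0)<0$; in the other case, the same argument is run backwards in time.

Suppose that $E(t_i)=-\kappa_i\leq-c'\sqrt\eps$. By \eqref{e:mono}, $E\leq-\kappa_i/2$ at all later times of $I$. Set $t_{i+1}=t_i+L\sqrt{\kappa_i}$, where $L$ is a large constant. If $t_{i+1}\in I$, then $[t_i,t_{i+1}]$ contains at least $cL\kappa_i/\eps$ turns by Step 3, and \eqref{e:mono} gives $\kappa_{i+1}\geq2\kappa_i$. Because of this geometric growth, as long as $t_0,\dots,t_i$ lie in $I$ we have
$$t_{i+1}-t_0\leq4L\sqrt{\kappa_i}\leq4L\sup_I|E|^{1/2}.$$
The right-hand side tends to $0$ along our sequence of solutions. For a late enough solution, all the $t_i$ thus lie in $I$, and $\kappa_i\to\infty$. This contradicts the boundedness of $E$, and Proposition \ref{p:example} is proved. \qed

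\section*{Appendix}
\appendix
\section{Two semiclassical lemmas}

We refer to \cite{Zwo12} and \cite[Appendix E]{DZ19}. All families depending on $h$ are polynomially bounded in $1/h$ in some local Sobolev space. A family is \emph{negligible} if it is $O(h^\infty)$ in $C^\infty$. The semiclassical wave-front set $WF_h$ is taken in the fibre-compactified cotangent bundle, so that it is empty exactly for negligible families. A finite point lies outside $WF_h$ if and only if the FBI transform is $O(h^\infty)$ near that point. If $f_h$ has fixed compact support and $WF_h(f_h)$ has no point at infinity, then, at finite points,
\begin{equation}\label{e:compose}
WF_h(\mathcal K_hf_h)\subset WF_h'(\mathcal K_h)\circ WF_h(f_h).
\end{equation}

\begin{lemm}\label{l:propag}
Let $f_h$ be smooth and supported in a fixed compact subset of $[0,\infty)\times M$. Let $u_h$ solve $\Box u_h=f_h$ with zero Cauchy data.
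\begin{enumerate}
\item If $f_h$ is negligible for $t\leq t^*$, so is $u_h$.
\item Suppose that $f_h$ vanishes in a fixed neighbourhood of $t=0$, and that $WF_h(f_h)$ is a compact set of finite points with $\tau\neq0$. Then $WF_h(u_h)$ is contained in the union of $WF_h(f_h)$ and of the forward bicharacteristics issued from $WF_h(f_h)\cap\{\tau^2=p\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $u_h(t)=\int_0^tS(t-t')f_h(t')\,dt'$, and $S$ commutes with $\Delta$. In the first case, all the $\partial_t^j\Delta^ku_h$ are therefore $O(h^\infty)$ in $L^2$ for $t\leq t^*$. The subelliptic estimates for $\Delta$ give Point 1.

In the second case, the bicharacteristics in question stay, for bounded times, in a compact subset of $\{\tau\neq0\}$. There the symbol $p-\tau^2$ of $h^2\Box$ is of real principal type, and $t$ is strictly monotone along its flow. The usual microlocal parametrix gives a family $\tilde u_h$, vanishing near $t=0$ and compactly supported in space for bounded times, which has the stated wave-front set and for which $\Box\tilde u_h-f_h$ is negligible. By Point 1, $u_h-\tilde u_h$ is negligible.
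\end{proof}

\begin{lemm}\label{l:approx}
Let $\psi$ be a smooth real function near $q\in M$, and let $\kappa>|d\psi(q)|$. If $\chi\in C_0^\infty(M)$ is supported close enough to $q$, there is a family $f_h$ in the complexification of $\cB_s$ such that $f_h|_M-\chi e^{i\psi/h}$ is negligible and $\|f_h\|\leq Ch^{-n'}e^{(\kappa/h)^{1/s}}$.
\end{lemm}

\begin{proof}
Extend $\psi$ to a neighbourhood of $q$ in $\R^{n'}$, with zero normal derivative at $q$. Extend $\chi$ to a smooth function with compact support in the open set $\{|d\psi|<\kappa\}$, and put $W=\chi e^{i\psi/h}$. Define $f_h$ by $\widehat{f_h}=\mathbf 1_{|\xi|\leq\kappa/h}\widehat W$. The bound on $\|f_h\|$ follows from $|\widehat W|\leq C$. For $|\xi|\geq\kappa/h$, non-stationary phase gives $\widehat W(\xi)=O(|\xi|^{-\infty})$ uniformly in $h$. So $f_h-W$ is negligible.
\end{proof}

\end{document}
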